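# Learning DNF in time $2^{\tilde O(n^{1/4})}$

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that exactly learns polynomial-size DNF formulas on $n$ variables from equivalence queries in time $2^{\tilde O(n^{1/4})}$. The same bound follows for distribution-free PAC learning from random examples. This is the first improvement of the exponent $1/3$ obtained by Klivans and Servedio in 2001. It is also below the Razborov–Sherstov lower bound for learning with a fixed set of features.

With membership queries as well, we exactly learn $k$-term DNF in time $\mathrm{poly}(n)\,2^{\tilde O(k^{1/4})}$, improving the bound $\mathrm{poly}(n)\,2^{\tilde O(\sqrt k)}$ of Alman, Nadimpalli, Patel and Servedio. We also agnostically learn conjunctions and polynomial-size decision trees under arbitrary distributions in time $2^{\tilde O(n^{1/4})}$.

## 1. Introduction

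In an *equivalence query*, the learner proposes a hypothesis. It is either told that the hypothesis equals the target, or given an arbitrary counterexample. In a *membership query*, it asks for the value of the target at a point. Our hypotheses need not be DNF formulas, but they can be evaluated within the stated time bounds. The learner is given an upper bound on the number of terms. The notation $\tilde O(t)$ means $t(\log t)^{O(1)}$.

### 1.1 Previous results

**DNF without membership queries.** Valiant [V84] posed the problem of learning DNF. Bshouty [B96] and Tarui and Tsukiji [TT99] learned polynomial-size DNF in time $2^{\tilde O(\sqrt n)}$. Klivans and Servedio [KS04] learned $s$-term DNF in time $2^{O(n^{1/3}\log n\log s)}$. This has remained the best bound in both the PAC and the equivalence-query model; see [CFPS26] for a recent account.

Razborov and Sherstov [RS10] proved a matching barrier. If every $n^{1/3}$-term DNF is a linear threshold function of a fixed set of features, then that set has size $2^{\Omega(n^{1/3})}$. Patel [P26] recently showed that the particular formulas in this lower bound, whose terms lie in known disjoint blocks, can be learned faster.

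**DNF with membership queries.** Blum and Rudich [BR92] learned $k$-term DNF in time $\mathrm{poly}(n,2^k)$. Alman, Nadimpalli, Patel and Servedio [ANPS25a] improved this to $\mathrm{poly}(n)\,2^{\tilde O(\sqrt k)}$. The same authors gave a quasipolynomial-time PAC algorithm with membership queries for the case where all terms have equal length [ANPS25b].

**Agnostic learning.** Kalai, Klivans, Mansour and Servedio [KKMS08] agnostically learned conjunctions in time $2^{\tilde O(\sqrt n)}$. Diakonikolas, Kane and Ren [DKR25] and Chen, Patel and Servedio [CPS26] improved this to $2^{\tilde O(n^{1/3})}$.

### 1.2 New results

Throughout, $n,s,k\ge2$ and $0<\varepsilon<1/2$.

**Theorem A.** A deterministic algorithm exactly learns $s$-term DNF over $\{0,1\}^n$ from equivalence queries alone in time
$$\exp\big(O(n^{1/4}\log^2 n\,\log s\,\log(ns))\big).$$

By Angluin's reduction [A88], $s$-term DNF is therefore PAC learnable under every distribution, from random examples alone, in this time multiplied by $\mathrm{poly}(1/\varepsilon,\log(1/\delta))$.

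**Theorem B.** A randomized algorithm exactly learns $k$-term DNF over $\{0,1\}^n$ from membership and equivalence queries, with probability at least $2/3$, in time $\mathrm{poly}(n)\,2^{\tilde O(k^{1/4})}$.

Polynomial time thus suffices for $(\log n)^4/(\log\log n)^{O(1)}$ terms. The previous bound was $(\log n)^2/(\log\log n)^{O(1)}$.

Let $\mathcal C_s$ be the class of functions $\{0,1\}^n\to\{0,1\}$ of the form $\sum_j c_jC_j$, where the $C_j$ are conjunctions and $\sum_j|c_j|\le s$. It contains all conjunctions and all decision trees with $s$ leaves.

**Theorem C.** Given samples from any distribution on $\{0,1\}^n\times\{0,1\}$, one can find, with probability at least $2/3$, a hypothesis with error at most $\min_{g\in\mathcal C_s}\Pr[g(x)\ne y]+\varepsilon$ in time
$$\exp\big(O(n^{1/4}\log^2n\,\log(s/\varepsilon)\log(ns/\varepsilon))\big).$$

### 1.3 Method and sources

A conjunction is false exactly when its set $A$ of literals meets the set $X$ of literals falsified by the example. We construct a randomized protocol with polylogarithmic communication between Alice, who holds $A$, and Bob, who holds $X$. It has two properties.

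- It accepts *every* intersecting pair with probability $\Omega(1/\sqrt n)$.
- For *every* $A$, it almost never accepts a disjoint pair, on average over the examples.

The acceptance probability is a linear function of quasipolynomially many features of $X$. A Chebyshev polynomial of degree $\tilde O(n^{1/4})$ amplifies the gap $1/\sqrt n$, so every conjunction is approximately linear in $2^{\tilde O(n^{1/4})}$ features. The protocol is built online from the examples, which is why [RS10] does not apply.

In the protocol, the players try to increase a unit vector on the coordinates of their own sets. If neither can, linear programming duality shows that both sets are spread out. The main lemma says that such sets almost always intersect.

Several ingredients come from earlier work.

- Chebyshev amplification for DNF is from [TT99, KS04]. Running an attribute-efficient learner [L88] over adaptively built features is from [ANPS25a].
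- Lemma 4 is a tensor form of the positivity argument of Kelley and Meka [KM23]; see also [KLM24].
- Babai, Frankl and Simon [BFS86] showed that disjointness has communication complexity $\tilde\Theta(\sqrt n)$ under product distributions.
- Bottesch, Gavinsky and Klauck [BGK15] obtained the exponent $1/4$ for the quantum version of that problem. Their theorem concerns constant error and a known distribution on both inputs. We use a different protocol, since we need inverse-polynomial error, a guarantee for every $A$, and an efficient online construction.

Sections 2–5 prove Theorems A and C. Section 6 proves Theorem B.

## 2. A game for set intersection

Fix a universe $[m]$ with $m\ge2$. We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor. Set
$$\lambda=\tfrac{51}{50},\qquad h=\lceil\log_\lambda(4\sqrt m)\rceil,\qquad \gamma=\frac1{2\sqrt m}.$$
We will use the fact that $\lambda^{34}<2$.

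A *state* is a nonnegative vector $v\in\mathbb R^m$ with $\|v\|\le1$ whose entries are multiples of $1/(51m)$. For a nonzero vector $y\ge0$, let $\hat y$ be obtained from $y/(\lambda\|y\|)$ by rounding each entry up to such a multiple. Then $\|\hat y\|\le\frac{50}{51}+\frac1{51}=1$, so $\hat y$ is a state. Also
$$y\le\lambda\|y\|\,\hat y\quad\text{entrywise.}\tag{1}$$

A *menu* is a set $\mathcal V$ of states containing the basis vectors $e_1,\dots,e_m$. Given a state $v$ and a menu $\mathcal V$, a *move* for a set $X\subseteq[m]$ is a probability distribution $\pi$ on $\mathcal V$ such that
$$\mathbb E_{w\sim\pi}[w_i]\ge\lambda v_i\quad\text{for all }i\in X.$$
If there is no move, we call $X$ *stuck*.

**Lemma 1.** If $X$ is stuck, it has a *certificate*: a vector $\xi\ge0$ supported on $X$ with
$$\langle\xi,v\rangle=1,\qquad\langle\xi,w\rangle\le\lambda\ \text{ for all }w\in\mathcal V.$$
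Every certificate satisfies $\|\xi\|\le\lambda\sqrt m$.

*Proof.* A stuck set is nonempty, and $\max_\pi\min_{i\in X}(\mathbb E_\pi[w_i]-\lambda v_i)<0$. By the minimax theorem, some probability vector $p$ on $X$ satisfies $\langle p,w\rangle<\lambda\langle p,v\rangle$ for all $w\in\mathcal V$. In particular $\langle p,v\rangle>0$. Take $\xi=p/\langle p,v\rangle$. The choices $w=e_i$ give the norm bound. ∎

Fix a deterministic polynomial-time linear programming algorithm that returns a move if one exists, and a certificate otherwise. We call its output *the* move or *the* certificate.

**The game.** Alice holds $A\subseteq[m]$ and Bob holds $X\subseteq[m]$. The initial state is $\hat{\mathbf 1}$, where $\mathbf 1$ is the all-ones vector. In each of at most $h$ steps, the players are given a menu, which may depend on the transcript so far.

1. If $A$ is not stuck, Alice samples the next state from her move.
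2. Otherwise, if $X$ is not stuck, Bob samples the next state from his move.
3. If both are stuck, they stop and accept.

After $h$ moves they reject.

**Lemma 2.** For any choice of menus, if $A\cap X\neq\emptyset$ then the game accepts with probability at least $\gamma$.

*Proof.* Fix $i\in A\cap X$. We claim that from state $v$ with $j$ steps remaining, the acceptance probability is at least $v_i-\lambda^{-j}$. Since $v_i\le1$, this holds if $j=0$ or if both players are stuck.

Otherwise one player moves, and $i$ belongs to that player's set. By induction, the acceptance probability is at least
$$\lambda v_i-\lambda^{-(j-1)}=\lambda(v_i-\lambda^{-j}).$$
It is also nonnegative, so the claim follows.

At the start, $v_i-\lambda^{-h}\ge\frac1{\lambda\sqrt m}-\frac1{4\sqrt m}\ge\gamma$. ∎

## 3. Menus for which stuck sets intersect

### 3.1 Two tensor inequalities

Let $H$ be a real tensor indexed by $[m]^r$. For a prefix $\sigma\in[m]^j$, let $H_\sigma$ be the subtensor obtained by fixing the first $j$ indices to $\sigma$. For $j<r$, put
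$$y^\sigma=(\|H_{\sigma1}\|,\dots,\|H_{\sigma m}\|),$$
so that $\|y^\sigma\|=\|H_\sigma\|$. Let $\mathrm{Prof}(H)$ be the set of states $\widehat{y^\sigma}$, where $\sigma$ ranges over the prefixes of length less than $r$ with $H_\sigma\ne0$. It has at most $m^r$ elements.

**Lemma 3.** If $\alpha\ge0$ and $\langle\alpha,w\rangle\le\lambda$ for all $w\in\mathrm{Prof}(H)$, then
$$|\langle\alpha^{\otimes r},H\rangle|\le\lambda^{2r}\|H\|.$$

*Proof.* We show by induction on $j$ that $|\langle\alpha^{\otimes j},H_\sigma\rangle|\le\lambda^{2j}\|H_\sigma\|$ for every $\sigma$ of length $r-j$. This is trivial if $j=0$ or $H_\sigma=0$. Otherwise, the induction hypothesis and (1) give
$$|\langle\alpha^{\otimes j},H_\sigma\rangle|\le\lambda^{2j-2}\sum_i\alpha_i\|H_{\sigma i}\|\le\lambda^{2j-1}\|H_\sigma\|\,\langle\alpha,\widehat{y^\sigma}\rangle\le\lambda^{2j}\|H_\sigma\|.\qquad∎$$

**Lemma 4.** Suppose $\|v\|\le1$, and suppose $b_t\ge0$ and $\langle\xi_t,v\rangle=1$ for all $t$. For an integer $L\ge1$, put
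$$M=\sum_tb_t\,\xi_t^{\otimes16L},\qquad H=\sum_tb_t\,(\xi_t-v)^{\otimes L}.$$
Then $\|H\|\le4^{-L}\|M\|$.

*Proof.* Let $\zeta_t=\xi_t-v$ and $c=2-\|v\|^2\ge1$. Then $\langle\xi_t,\xi_{t'}\rangle=c+\langle\zeta_t,\zeta_{t'}\rangle$. By the binomial theorem,
$$\|M\|^2=\sum_{t,t'}b_tb_{t'}\big(c+\langle\zeta_t,\zeta_{t'}\rangle\big)^{16L}=\sum_{j=0}^{16L}\binom{16L}{j}c^{16L-j}\Big\|\sum_tb_t\zeta_t^{\otimes j}\Big\|^2.$$
Every term of the last sum is nonnegative. The term $j=L$ is at least $16^L\|H\|^2$. ∎

### 3.2 Maintaining the menu at one state

Fix an even integer $L\ge2$, and put $K=(2m)^{16L}$.

A *node* has a fixed state $v$ and receives a sequence of *records* $(b,X,\xi)$. Here $b\in(0,1]$ is the *weight*, $X$ is a set that is stuck for $v$ and the node's current menu, and $\xi$ is the certificate of $X$.

The node works in *epochs*. At the start of an epoch it computes the following sums over all its earlier records:
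$$W=\sum b,\qquad M=\sum b\,\xi^{\otimes16L},\qquad H=\sum b\,(\xi-v)^{\otimes L}.$$
Its menu for the whole epoch is
$$\{e_1,\dots,e_m\}\cup\mathrm{Prof}(M)\cup\mathrm{Prof}(H),$$
which has at most $K$ elements. The epoch ends as soon as the records received during it have total weight at least $1+W/K$.

Call a record $(b,X,\xi)$ *bad for $A$* if $A\cap X=\emptyset$ and $A$ is stuck in the epoch in which the record arrives.

**Lemma 5 (main lemma).** Suppose a node receives records of total weight $W^*$. Then it starts at most $1+K\log_2(1+W^*)$ epochs. For every $A\subseteq[m]$, the records that are bad for $A$ have total weight at most
$$3\cdot2^{-L}W^*+2K.$$

*Proof.* Each completed epoch multiplies $W+K$ by at least $1+1/K\ge2^{1/K}$. This gives the first claim.

We next bound $\|M\|$. Let $\Lambda=\lambda^{32L}$, and let $E$ be the sum of the squares of the weights of the completed epochs. We claim that at the start of every epoch,
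$$\|M\|\le\Lambda W+\sqrt{KE}.\tag{2}$$
Initially both sides are zero. Suppose an epoch of weight $\omega$ adds the tensor $\Delta$ to $M$. Its menu contains $\mathrm{Prof}(M)$, so Lemma 3 applies to each of its certificates and gives $\langle\Delta,M\rangle\le\omega\Lambda\|M\|$. Lemma 1 gives $\|\Delta\|\le\omega(\lambda\sqrt m)^{16L}\le\omega\sqrt K$. Therefore
$$\|M+\Delta\|^2\le(\|M\|+\omega\Lambda)^2+K\omega^2\le\Big(\Lambda(W+\omega)+\sqrt{K(E+\omega^2)}\Big)^2,$$
which proves (2).

The current epoch and all earlier epochs each have weight at most $2+W/K$. Hence $KE\le2KW+W^2\le(W+K)^2$, and (2) gives
$$\|M\|\le2\Lambda W+K.\tag{3}$$

Now fix $A$. If $A$ is never stuck, there are no bad records. Otherwise consider the last epoch in which $A$ is stuck. Let $\alpha$ be the certificate of $A$ in this epoch, and let $W,M,H$ be the sums at its start.

Every earlier bad record satisfies $\langle\alpha,\xi\rangle=0$, because the supports are disjoint. Hence $\langle\alpha,\xi-v\rangle=-1$. Since $L$ is even, the total weight of these records is at most
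$$\sum b\,\langle\alpha,\xi-v\rangle^L=\langle\alpha^{\otimes L},H\rangle\le\lambda^{2L}4^{-L}(2\lambda^{32L}W+K)\le2\cdot2^{-L}W+K.$$
Here we used Lemma 3, Lemma 4, inequality (3) and $\lambda^{34}<2$.

The epoch itself has weight at most $2+W/K\le K+2^{-L}W$, and later epochs contain no bad records. Adding the two bounds and using $W\le W^*$ completes the proof. ∎

## 4. Online features for all conjunctions

**Proposition 6.** Let $N\ge2$ and $0<\eta<1$. Let $L$ be the least positive even integer with $3h2^{-L}\le\eta$, and set
$$K=(2m)^{16L},\qquad J=\lceil1+K\log_2(1+N)\rceil,\qquad d=(2JK)^h.$$
There is a deterministic algorithm that reads sets $X_1,\dots,X_N\subseteq[m]$ and, before reading $X_t$, holds a map $\phi_t:2^{[m]}\to[0,1]^d$. Updates and evaluations take time $\mathrm{poly}(N,d)$.

For every input sequence and every $A\subseteq[m]$, there is $a_A\in[0,1]^d$ such that the numbers $p_t=\langle a_A,\phi_t(X_t)\rangle$ lie in $[0,1]$ and satisfy
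$$p_t\ge\gamma\ \text{ if }A\cap X_t\ne\emptyset,\qquad\qquad\sum_{t:\,A\cap X_t=\emptyset}p_t\le\eta N+d.$$

The vector $a_A$ may depend on the whole sequence, but it does not depend on $t$.

*Proof.* **The tree.** We maintain a tree of nodes at depths $0,\dots,h-1$. The root has state $\hat{\mathbf 1}$. Whenever a node of depth less than $h-1$ starts an epoch, it creates two children for each state $w$ in its menu, an *Alice child* and a *Bob child*. Both have state $w$ and no records.

The root is always *active*. Any other node is active if its parent is active and is still in the epoch that created it. At any time, the active nodes specify the menus for a game: when a player moves to $w$, play passes to that player's child with state $w$. A move from depth $h-1$ leads to rejection.

Each node will receive at most one record per input, so by Lemma 5 it starts at most $J$ epochs. We address a child by its parent's address, an epoch number, a player, and a position in the menu. The number of possible node addresses is then at most $2(2JK)^{h-1}=d/(JK)$. We index the coordinates of $\phi_t$ by pairs (address, epoch number), padding with zeros to dimension $d$.

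**The features.** For a set $X$, define $b_X(\text{root})=1$. For a child $\nu'$ of $\nu$ with state $w$, define $b_X(\nu')$ using the menu of the epoch that created $\nu'$:

- If $\nu'$ is an Alice child, then $b_X(\nu')=b_X(\nu)$.
- If $\nu'$ is a Bob child, then $b_X(\nu')=b_X(\nu)\pi(w)$, where $\pi$ is the move of $X$ at $\nu$. The value is $0$ if $X$ is stuck.

Similarly, define $a(\text{root})=1$, and:

- If $\nu'$ is an Alice child, then $a(\nu')=a(\nu)\pi(w)$, where $\pi$ is the move of $A$ at $\nu$. The value is $0$ if $A$ is stuck.
- If $\nu'$ is a Bob child, then $a(\nu')=a(\nu)$ if $A$ is stuck at $\nu$, and $0$ otherwise.

The game on $(A,X)$ visits an active node $\nu$ with probability exactly $a(\nu)b_X(\nu)$.

Let the $(\nu,e)$ coordinate of $\phi_t(X)$ be $b_X(\nu)$ if, at time $t$, the node $\nu$ is active, it is in epoch $e$, and $X$ is stuck there. Let the $(\nu,e)$ coordinate of $a_A$ be $a(\nu)$ if $\nu$ ever has an epoch $e$ and $A$ is stuck in it. All other coordinates are zero.

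Then $p_t$ is the acceptance probability of the game on $(A,X_t)$ at time $t$. So $p_t\in[0,1]$, and Lemma 2 gives $p_t\ge\gamma$ for intersecting sets.

**The update.** On reading $X_t$, consider every active node $\nu$ at which $X_t$ is stuck and $b_{X_t}(\nu)>0$. Give it the record $(b_{X_t}(\nu),X_t,\xi)$, where $\xi$ is the certificate of $X_t$ at $\nu$. Then end the epochs that have reached their threshold. The update does not use $A$.

**The error.** Let $W^*_\nu$ be the total weight that $\nu$ ever receives. Each game visits at most $h$ nodes, so
$$\sum_\nu a(\nu)W_\nu^*\le\sum_{t=1}^N\ \sum_{\nu\text{ active at time }t}a(\nu)b_{X_t}(\nu)\le hN.$$
By the definitions and Lemma 5,
$$\sum_{t:\,A\cap X_t=\emptyset}p_t=\sum_\nu a(\nu)\cdot(\text{weight at $\nu$ that is bad for }A)\le3\cdot2^{-L}hN+2K\frac d{JK}\le\eta N+d.$$

**Running time.** States have entries of $O(\log m)$ bits, so every linear program and its output have size $\mathrm{poly}(K)$. Each weight is a product of at most $h$ output entries. Each tensor has at most $K$ entries, and each entry is a sum over at most $N$ records. The rounding in $\mathrm{Prof}$ can be done exactly by comparing squares of rationals. So all computations take $\mathrm{poly}(N,d)$ bit operations. ∎

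**Theorem 7.** There is
$$D_0(n,\varepsilon)=\exp\big(O(n^{1/4}\log^2n\,\log(1/\varepsilon)\log(n/\varepsilon))\big)$$
such that for every $N\ge2$, the following holds with some $D\le D_0N^{1/10}$.

A deterministic algorithm reads $x_1,\dots,x_N\in\{0,1\}^n$ and, before reading $x_t$, holds a map $\psi_t:\{0,1\}^n\to[0,1]^D$. Updates and evaluations take time $\mathrm{poly}(N,D)$. For every input sequence and every conjunction $C$, there is a vector $z_C$ with $\|z_C\|_1\le D$ and
$$\sum_{t=1}^N\big|C(x_t)-\langle z_C,\psi_t(x_t)\rangle\big|\le\varepsilon N+D.$$

*Proof.* Let the universe be the $m=2n$ literals. Let $X_t$ be the set of literals falsified by $x_t$, and let $A$ be the set of literals of $C$. Then $C(x_t)=1$ exactly when $A\cap X_t=\emptyset$.

Put $r=\lceil m^{1/4}\log_2(4/\varepsilon)\rceil$, and apply Proposition 6 with $\eta=\varepsilon/(4r^2)$. Let $\mathrm{Ch}_r$ be the Chebyshev polynomial of degree $r$, and define
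$$q(p)=\frac{\mathrm{Ch}_r(1+\gamma-p)}{\mathrm{Ch}_r(1+\gamma)}.$$
We use four standard facts:

- $|\mathrm{Ch}_r|\le1$ on $[-1,1]$, and $\mathrm{Ch}_r$ is increasing on $[1,\infty)$.
- $\mathrm{Ch}_r(1+\gamma)\ge\frac12(1+\sqrt{2\gamma})^r$.
- The absolute values of the coefficients of $\mathrm{Ch}_r$ sum to at most $3^r$.
- A polynomial of degree $r$ bounded by $1$ in absolute value on $[0,1]$ has derivative bounded by $2r^2$ there (Markov's inequality for polynomials).

Since $\sqrt{2\gamma}=m^{-1/4}$, the denominator of $q$ is at least $2/\varepsilon$. Thus $|q|\le\varepsilon/2$ on $[\gamma,1]$. Also $q(0)=1$ and $|q|\le1$ on $[0,1]$, so $|1-q(p)|\le2r^2p$ there. It follows that
$$\sum_t|C(x_t)-q(p_t)|\le\frac{\varepsilon N}2+2r^2(\eta N+d)=\varepsilon N+2r^2d.$$

Set $D=(9d)^r\ge2r^2d$. Let $\psi_t$ list all products of at most $r$ coordinates of $\phi_t$, padded with zeros. The absolute values of the coefficients of $q$ sum to at most $9^r$. Expanding $q(\langle a_A,\phi_t\rangle)$ therefore gives $\langle z_C,\psi_t\rangle$ with $\|z_C\|_1\le9^rd^r=D$.

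It remains to bound $D$. We have $J=O(K\ln N)$, and $(\ln N)^j\le(10j)^jN^{1/10}$ for all $j\ge1$. Taking $j=rh$ gives
$$D\le\exp\big(O(rh\log(Krh))\big)\,N^{1/10}.$$
Finally, $h=O(\log n)$ and $\log(Krh)=O(\log n\,\log(n/\varepsilon))$. ∎

## 5. Proofs of Theorems A and C

We state the exact learner in a form that will also serve for Theorem B. A *frame* is a pair $(S,U)$, where $S$ is a conjunction and $U$ is a set of variables. Its *size* is $|U|$. A conjunction *fits* the frame if it equals $S\wedge Q$ for some conjunction $Q$ over $U$.

**Lemma 8.** For $u,s\ge2$ there is
$$\Gamma(u,s)=\exp\big(O(u^{1/4}\log^2u\,\log s\,\log(us))\big)$$
with the following property. Given $F\ge1$ frames of size at most $u$ and an integer $N\ge\Gamma\ln^2(4F)$, a deterministic algorithm makes equivalence queries until one succeeds or it has received $N$ counterexamples. It runs in time $\mathrm{poly}(n,F,N)$.

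If it receives $N$ counterexamples, then no DNF with at most $s$ terms, each fitting one of the frames, labels all of them correctly.

*Proof.* For each frame $(S,U)$, run Theorem 7 with $\varepsilon=1/(4s)$ on the counterexamples restricted to $U$, padded to $u$ variables. Let $\Psi_t(x)$ consist of the constant $1$, the coordinates of $S(x)\psi_t(x_U)$ for every frame, and the negatives of all these. It has at most $4FD$ coordinates.

Start with the all-ones weight vector $w_1$. The $t$-th hypothesis outputs $1$ exactly when $\langle w_t,\Psi_t(x)\rangle\ge0$. Let $x_t$ be the counterexample. Put $\sigma_t=1$ if its label is $1$, and $\sigma_t=-1$ otherwise. With $g_t=\sigma_t\Psi_t(x_t)$ and $\beta=1/(16sD)$, update
$$w_{t+1}(j)=w_t(j)\,(1+\beta g_t(j)).$$
Since $\langle w_t,g_t\rangle\le0$, the total weight never increases. Using $\ln(1+a)\ge a-a^2$ for $|a|\le1/2$, we obtain for every coordinate $j$
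$$\sum_{t=1}^Ng_t(j)\le\beta N+\frac{\ln(4FD)}\beta.\tag{4}$$

Suppose that $\bigvee_iC_i$ is a DNF as in the statement that labels every counterexample correctly. Then $\sigma_t(\sum_iC_i(x_t)-\frac12)\ge\frac12$ for all $t$. Write each $C_i$ as $S\wedge Q$ and approximate $Q$ by Theorem 7. Multiplying by $S(x_t)$ does not increase the error. This gives a nonnegative vector $z$ with $\|z\|_1\le2sD$ and
$$\sum_t\langle z,g_t\rangle\ge\frac N2-s(\varepsilon N+D)=\frac N4-sD.$$
By (4), the left side is at most $N/8+32s^2D^2\ln(4FD)$. Hence
$$N\le264s^2D^3\ln(4F)\le264s^2D_0^3N^{3/10}\ln(4F),$$
where $D_0=D_0(u,1/(4s))$. This is impossible if $\Gamma=(264s^2D_0^3)^2$. This choice also gives $D\le N$, and so the time bound holds. ∎

**Proof of Theorem A.** Apply Lemma 8 with the single frame consisting of the empty conjunction and all $n$ variables, and with $N=\lceil\Gamma(n,s)\ln^24\rceil$. The target labels every counterexample correctly, so one of the queries must succeed. ∎

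**Proof of Theorem C.** Draw $N$ examples $(x_t,y_t)$, and run Theorem 7 on the $x_t$ with accuracy $\varepsilon/(4s)$. Run online gradient descent, starting from $z_1=0$ and with step size $\beta=\varepsilon/(2D)$, on the losses
$$\ell_t(z)=|\langle z,\psi_t(x_t)\rangle-y_t|.$$
The subgradients have squared norm at most $D$. The standard regret bound [Z03] therefore says that, for every sequence and every $z$,
$$\sum_t\ell_t(z_t)\le\sum_t\ell_t(z)+\frac{\|z\|^2}{2\beta}+\frac{\beta DN}2.$$
Let $g=\sum_jc_jC_j\in\mathcal C_s$ have the optimal error $\mathrm{opt}$. Take $z=\sum_jc_jz_{C_j}$, so that $\|z\|\le sD$. Then
$$\sum_t\ell_t(z_t)\le\sum_t|g(x_t)-y_t|+\frac{\varepsilon N}2+sD+\frac{s^2D^3}\varepsilon.$$
Since $D\le D_0N^{1/10}$, the last two terms sum to at most $\varepsilon N/4$ for some $N=\mathrm{poly}(D_0,s,1/\varepsilon)$.

Choose $t\in[N]$ uniformly. Choose $\theta$ uniformly from $\{1/G,2/G,\dots,1\}$, where $G=\lceil4/\varepsilon\rceil$. Output the hypothesis
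$$x\mapsto\mathbf 1[\langle z_t,\psi_t(x)\rangle\ge\theta].$$
On any example, its probability of error over $\theta$ is at most the absolute loss plus $\varepsilon/4$. The pair $(z_t,\psi_t)$ is independent of $(x_t,y_t)$. Hence the expected error of the hypothesis is at most $\mathrm{opt}+\varepsilon$.

By Markov's inequality, the error is at most $\mathrm{opt}+2\varepsilon$ with probability at least $\varepsilon/2$. Repeat $O(1/\varepsilon)$ times, select the best hypothesis on a fresh sample, and rescale $\varepsilon$. ∎

## 6. Membership queries: proof of Theorem B

Let $f$ be a DNF with at most $k$ terms, none of them contradictory. We use membership queries to build frames of size $O(k\log^2k)$, and then apply Lemma 8. The corresponding variable sets in [ANPS25a] have size $O(k^2\log k)$, which would give no improvement here.

### 6.1 Stems in polynomial time

Put $\kappa=k+\lceil4k\ln(4k)\rceil$. A *stem* of a term $T$ is a set of literals $S\subseteq T$ with $|T\setminus S|\le\kappa$.

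Stems, protected variables and random flipping come from [BR92, ANPS25a]. The latter paper finds stems missing at most $2k$ literals in time $\mathrm{poly}(n)2^{\tilde O(\sqrt k)}$. Allowing $\kappa$ missing literals makes polynomial time possible.

**Lemma 9.** Given $y$ with $f(y)=1$, one can find in polynomial time a conjunction that, with probability at least $1/4$, is a stem of a term satisfied by $y$.

*Proof.* If $n\le\kappa$, output the empty conjunction. Otherwise start at $z=y$ and repeat the following step $\lfloor n/(2k)\rfloor$ times. Pick $i\in[n]$ uniformly, and flip $z_i$ if $z_i=y_i$ and the flip keeps $f(z)=1$. At the end, output the set $S$ of literals true at $z$ whose flipping makes $f$ zero.

For each term violated by $y$, *protect* one variable on which $y$ violates it. With probability at least $1/2$, no protected variable is ever picked. Call a term *live* if $z$ satisfies it. As long as no protected variable has been picked, the set of live terms can only shrink, because no flip is undone. This set is never empty.

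A variable of a live term $T$ is *splitting* if some other live term does not contain it. Picking a splitting variable flips it and kills $T$. Let $\mathcal E_j$ be the event that, after $j$ steps, no protected variable has been picked and $T$ is live with at least $\kappa-k$ splitting variables. Then $\mathcal E_{j+1}\subseteq\mathcal E_j$, and
$$\Pr[\mathcal E_{j+1}]\le\Big(1-\frac{\kappa-k}n\Big)\Pr[\mathcal E_j].$$
There are at least $n/(4k)$ steps, so the final event has probability at most $1/(4k)$. Take a union bound over $T$. With probability at least $1/4$, no protected variable is picked and every live term ends with fewer than $\kappa-k$ splitting variables.

In that case, let $T$ be any term that is live at the end. It is satisfied by $y$, and $S\subseteq T$. Flipping a variable of $T$ that is neither protected nor splitting kills all live terms. It revives no term, since every other term is violated at a protected or previously flipped variable. So the corresponding literal is in $S$, and $|T\setminus S|\le\kappa$. ∎

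### 6.2 Finding variables from negative examples

Let $g$ be a DNF with at most $k$ terms. For a set $U$ of variables and a point $z$, let $p_U(z)$ be the probability that $g(x)=1$ when $x$ agrees with $z$ on $U$ and is uniform elsewhere.

A *sweep* starts from a point where $g=0$ and visits the variables outside $U$ in increasing order. If flipping the visited variable would make $g=1$, the variable is *critical* and is left unchanged. Otherwise it is replaced by a fresh uniform bit. Thus $g$ remains $0$.

The procedure $\mathrm{Probe}(U,z)$ makes $c=\lceil\log_2k\rceil+2$ consecutive sweeps starting from $z$. It returns the set of critical variables of the last sweep.

**Lemma 10.** For every set $U_0$ of variables and every integer $\ell\ge1$, there is a set $Z\supseteq U_0$ with $|Z\setminus U_0|\le(2\ell+3)k$ and the following property. For every $U\subseteq Z$ and every $z$ with $g(z)=0$, the output $B$ of $\mathrm{Probe}(U,z)$ satisfies
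$$\Pr[B\ne\emptyset]\ge p_U(z),\qquad\Pr[B\not\subseteq Z]\le ck(k+2)2^{-\ell}.$$

*Proof.* Draw the bits of the last sweep in advance. If no variable is critical, the sweep reaches the point given by these bits, and $g$ is $0$ there. This proves the first inequality.

Put $\rho=2\ell+3$. For a set $Z$, let $e(Z)$ count the terms whose variables all lie in $Z$. Choose $Z\supseteq U_0$ maximal under inclusion subject to $|Z\setminus U_0|\le\rho\,e(Z)$. By maximality,

> $(*)$ any $b\ge1$ terms not contained in $Z$ together have more than $\rho b$ variables outside $Z$.

Let $B_j$ be the set of critical variables of sweep $j$. For $i\in B_j$, choose a *blocker*: a term that would become true if $i$ were flipped when it is visited. This term remains violated at $i$ for the rest of the sweep. Hence distinct elements of $B_j$ have distinct blockers, and $|B_j|\le k$.

Fix a term $T$ and a sweep. For each noncritical variable of $T$ outside $U$, in order, record whether its new value satisfies its literal in $T$. Criticality is determined before the new bit is drawn, so this list is an initial segment of a sequence of independent fair coins. Its length has at most $k+1$ possible values, since at most $k$ variables are critical.

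It follows that, except with probability $(k+2)2^{-\ell}$, the list neither begins nor ends with $\ell$ consecutive successes. Assume that this holds for every term and every sweep. We show that then $B_c\subseteq Z$.

Let $T$ be the blocker of $i\in B_j$, where $j\ge2$. When $i$ is visited, all other literals of $T$ are true. The variables before $i$ hold their values from sweep $j$, and those after $i$ hold their values from sweep $j-1$. By our assumption, all but at most $2\ell$ variables of $T$ therefore lie in $U\cup B_{j-1}\cup B_j$.

Put $b_j=|B_j\setminus Z|$. If $j\ge2$ and $b_j>0$, apply $(*)$ to the blockers of $B_j\setminus Z$. Since $U\subseteq Z$, we get
$$\rho b_j<b_{j-1}+b_j+2\ell b_j.$$
Thus $b_j\le b_{j-1}/2$ for all $j\ge2$. Since $b_1\le k$, we have $b_c=0$. ∎

### 6.3 Building a frame

Write $T|_U$ for the conjunction of the literals of $T$ whose variables lie in $U$. The walks to maximal positive points below are in the spirit of Bshouty's monotone theory [B95].

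**Lemma 11.** There are $u=O(k\log^2k)$ and a randomized procedure with the following properties. Its inputs are membership access to a DNF $g$ with at most $k$ terms, a set $Y^-\subseteq g^{-1}(0)$, and a point $y$. It runs in time $\mathrm{poly}(n,k,|Y^-|)$, and it either aborts or outputs a set $U$ of at most $u$ variables.

Suppose $y$ satisfies a term of $g$ of length at most $\kappa$. Then, with probability at least $1/2$, the procedure outputs a set $U$ for which some term $T$ of $g$ has both of these properties:

- $T$ has at most $\log_2(2k)$ variables outside $U$.
- $T|_U$ is satisfied by $y$ and by no point of $Y^-$.

*Proof.* By negating variables, assume $y=0$. Let $\ell=\lceil C\log_2k\rceil$ for a large constant $C$, and put
$$u_0=k+\lceil2\kappa\ln(4k)\rceil,\qquad u=u_0+(2\ell+3)k.$$
Start with $P=\emptyset$ and run at most $k$ *phases* of the following form. Abort if a limit on repetitions is exceeded or if $|U|>u$.

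1. Starting from $0$, set each variable outside $P$ to $1$ independently with probability $1/(2\kappa)$. If the resulting point is positive, keep raising single variables outside $P$ from $0$ to $1$, for as long as this can be done with $g$ remaining $1$. Repeat this trial at most $O(\log k)$ times, until it produces a positive point $t$ with at most $u_0$ zeros. Let $U=U_0$ be the set of zeros of $t$.

2. Estimate $p_U(z)$ to within $1/(16k)$ for every $z\in Y^-$. If some estimate is at least $3/(8k)$, call $\mathrm{Probe}(U,z)$ for that $z$ until it returns a nonempty set, using at most $O(k\log(ku))$ calls. Add this set to $U$ and repeat step 2. If no estimate is this large, go to step 3.

3. Query $O(\log k)$ independent uniform points $x$ with $x_U=0$. If all are positive, output $U$. Otherwise take a negative one. It satisfies $x\le t$, since $U\supseteq U_0$. Raise its coordinates one at a time towards $t$ until $g$ first becomes $1$. Add the last raised variable to $P$ and start a new phase.

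*The number of phases.* Suppose step 3 adds $i$ to $P$. The first positive point of the walk vanishes on the old set $P$. A term satisfied there contains the unnegated literal $x_i$ and has no unnegated variable in the old $P$. So the number of terms with no unnegated variable in $P$ strictly decreases. This number is always at least one, because $0$ satisfies a term. Hence $|P|<k$, and $k$ phases suffice.

*Step 1.* The short term satisfied by $0$ survives the random assignment with probability at least $1/2$. With probability at least $3/4$, every term with more than $2\kappa\ln(4k)$ negated variables outside $P$ has one of them set to $1$. Such a term stays false under further raising.

When raising stops, every zero of $t$ outside $P$ occurs negated in every term satisfied by $t$. So if both events occur, $t$ has at most $u_0$ zeros. Each trial therefore succeeds with probability at least $1/4$.

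*Step 2.* There are at most $k(u+1)$ iterations in total. By Hoeffding's inequality, polynomially many queries make all estimates accurate with high probability. Then $\mathrm{Probe}$ is called only when $p_U(z)\ge1/(4k)$, so each call returns a nonempty set with probability at least $1/(4k)$.

The total number of calls is $O(k^2u\log(ku))$. Apply Lemma 10 to the set $U_0$ of each phase. For large $C$, with high probability every returned set lies in the corresponding set $Z$. In that case $U\subseteq Z$ throughout the phase, and so $|U|\le u$.

*Step 3.* With high probability, no phase outputs a set $U$ with $p_U(0)<1/2$.

Choose the constants so that all these failure probabilities sum to at most $1/2$. If no failure occurs, the procedure outputs $U$ with $p_U(0)\ge1/2$ and with $p_U(z)<1/(2k)$ for all $z\in Y^-$.

Some term $T$ is then satisfied with probability at least $1/(2k)$ by a uniform point with $x_U=0$. So $0$ satisfies $T|_U$, and $T$ has at most $\log_2(2k)$ variables outside $U$. Any point $z$ satisfying $T|_U$ has $p_U(z)\ge1/(2k)$, and hence is not in $Y^-$. ∎

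### 6.4 The algorithm

Set
$$s=\big\lceil k^2\,(u+\log_2(2k)+1)^{\log_2(2k)}\big\rceil=2^{O(\log^2k)},$$
and let $R=O(\log s)$ be sufficiently large. We maintain sets $Y^+$ and $Y^-$ of positive and negative examples and an ordered list $\mathcal S$ of conjunctions, all initially empty. We also maintain a list of frames, initially containing only $(\emptyset,\emptyset)$.

Run at most $2s+1$ *stages* of the following form.

1. Run Lemma 8 afresh with the current frames and the parameters $u,s,N$. Halt if a query succeeds. Otherwise add the $N$ counterexamples to $Y^+$ and $Y^-$.

2. For each $y\in Y^+$, run Lemma 9 independently $R$ times, and append the outputs to $\mathcal S$.

3. For each $S\in\mathcal S$ and each $y\in Y^+$ satisfying $S$, run Lemma 11 independently $R$ times. Use the formula $g=f|_S$ obtained by making the literals of $S$ true, together with the points of $Y^-$ that satisfy $S$. For each output $U$, append the frame $(S,U)$.

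**Running time.** The number $F$ of frames never exceeds $1+(2s+1)^4N^2R^2$. The requirement $N\ge\Gamma(u,s)\ln^2(4F)$ can therefore be met with
$$N=\mathrm{poly}(\Gamma(u,s),s)=2^{\tilde O(k^{1/4})}.$$
The total time is $\mathrm{poly}(n)\,2^{\tilde O(k^{1/4})}$.

**Correctness.** For each term $T$ of $f$, let $S_T$ be the first stem of $T$ in $\mathcal S$. It is undefined until such a stem appears, and it never changes afterwards.

A *candidate* is a pair $(T,Q)$ with the following properties: $S_T$ is defined, $Q$ has at most $u$ literals, and $Q$ is obtained from a term of $f|_{S_T}$ by deleting at most $\log_2(2k)$ literals. There are at most $s$ candidates over the whole run.

A candidate is *found* if some listed frame $(S_T,U)$ has all variables of $Q$ in $U$. It is *refuted* if some point of $Y^-$ satisfies $S_T\wedge Q$. Both properties are permanent. A stage *makes progress* if it finds a new candidate, or refutes a candidate that was found and unrefuted. At most $2s$ stages can make progress.

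At the start of a stage, let $G$ be the disjunction of the conjunctions $S_T\wedge Q$ over all found, unrefuted candidates. If the stage does not halt, Lemma 8 gives a counterexample that $G$ labels incorrectly.

- If this counterexample is negative, it satisfies a term of $G$. It refutes the corresponding candidate, so the stage makes progress.

- Otherwise it is a positive point $y$ with $G(y)=0$. The following then holds except with probability $(3/4)^R+2^{-R}\le1/(10s)$. After step 2, $S_T$ is defined for some term $T$ satisfied by $y$. The term $T\setminus S_T$ of $f|_{S_T}$ has length at most $\kappa$ and is satisfied by $y$. By Lemma 11, after step 3 there is a found, unrefuted candidate $(T,Q)$ such that $y$ satisfies $S_T\wedge Q$. Since $G(y)=0$, this candidate was not found at the start of the stage. So the stage makes progress.

With probability at least $1-(2s+1)/(10s)\ge2/3$, every stage that does not halt makes progress. In that case the algorithm halts, with a correct hypothesis, within $2s+1$ stages. This proves Theorem B. ∎

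## 7. What remains open

The exponent $1/4$ cannot be lowered just by improving Lemma 2. Suppose a protocol with polylogarithmic communication had the error guarantee of Proposition 6 and accepted intersecting pairs with probability $m^{-1/2+c}$, for some $c>0$. Repeating it would solve disjointness under product distributions with $o(\sqrt m)$ communication, contradicting [BFS86]. Whether polynomial-size DNF can be learned in time $2^{n^{o(1)}}$ remains open.

## References

- [A88] D. Angluin. Queries and concept learning. *Machine Learning*, 1988.
- [ANPS25a] J. Alman, S. Nadimpalli, S. Patel, R. Servedio. Faster exact learning of $k$-term DNFs with membership and equivalence queries. FOCS 2025.
- [ANPS25b] J. Alman, S. Nadimpalli, S. Patel, R. Servedio. DNF learning via locally mixing random walks. STOC 2025. arXiv:2505.18839.
- [B95] N. Bshouty. Exact learning Boolean functions via the monotone theory. *Information and Computation*, 1995.
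- [B96] N. Bshouty. A subexponential exact learning algorithm for DNF using equivalence queries. *Information Processing Letters*, 1996.
- [BFS86] L. Babai, P. Frankl, J. Simon. Complexity classes in communication complexity theory. FOCS 1986.
- [BGK15] R. Bottesch, D. Gavinsky, H. Klauck. Correlation in hard distributions in communication complexity. RANDOM 2015. arXiv:1508.05189.
- [BR92] A. Blum, S. Rudich. Fast learning of $k$-term DNF formulas with queries. STOC 1992.
- [CFPS26] X. Chen, A. Fatehpuria, S. Patel, R. Servedio. Learning depth-3 circuits with polynomial savings. arXiv:2609.18166, 2026.
- [CPS26] X. Chen, S. Patel, R. Servedio. A mysterious connection between tolerant junta testing and agnostically learning conjunctions. STOC 2026.
- [DKR25] I. Diakonikolas, D. Kane, L. Ren. Faster algorithms for agnostically learning disjunctions and their implications. COLT 2025.
- [KKMS08] A. Kalai, A. Klivans, Y. Mansour, R. Servedio. Agnostically learning halfspaces. *SIAM J. Computing*, 2008.
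- [KLM24] Z. Kelley, S. Lovett, R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. STOC 2024.
- [KM23] Z. Kelley, R. Meka. Strong bounds for 3-progressions. FOCS 2023.
- [KS04] A. Klivans, R. Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$. *JCSS*, 2004. Preliminary version in STOC 2001.
- [L88] N. Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. *Machine Learning*, 1988.
- [P26] S. Patel. A separation between distribution-free SQ learning and dimension complexity. arXiv:2609.19780, 2026.
- [RS10] A. Razborov, A. Sherstov. The sign-rank of $\mathrm{AC}^0$. *SIAM J. Computing*, 2010.
- [TT99] J. Tarui, T. Tsukiji. Learning DNF by approximating inclusion-exclusion formulae. CCC 1999.
- [V84] L. Valiant. A theory of the learnable. *Communications of the ACM*, 1984.
- [Z03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
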